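\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\bS}{\mathbb S}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\MinA}{MinA}

\title{Width, Volume, and Scalar Curvature in Dimension Three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Marques--Neves theorem bounds the width of a three-sphere with scalar curvature at least $6$ and positive Ricci curvature. Tunnel constructions show that it fails without the Ricci hypothesis. We determine what scalar curvature alone implies. A closed three-manifold with nonnegative scalar curvature has Almgren--Pitts width at most $14(1+b_1)^{1/3}\vol^{2/3}$, and it contains a closed minimal surface of area at most $14\vol^{2/3}$. Similar bounds hold for negative lower bounds on the scalar curvature. If the scalar curvature is at least $6$ and $b_1=0$, the width grows at most logarithmically in the volume. The logarithm and the power of $b_1$ are optimal. Moreover, if sweepouts are allowed to branch, the sharp bound $4\pi$ and its rigidity statement hold with no Ricci hypothesis. The sweepouts are built from a branching version of inverse mean curvature flow.
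\end{abstract}

\maketitle

\section{Introduction}

A lower bound on scalar curvature says little about the distances or the volume of a manifold, but in dimension three it can say a great deal about areas. The model result is due to Marques and Neves \cite{MN}. If a metric on $\bS^3$ has scalar curvature $R\geq 6$ and positive Ricci curvature, then its min-max width is at most $4\pi$, and only the unit round metric attains this value.

The Ricci hypothesis cannot be dropped. Montezuma \cite{Mo} joined spheres by tunnels along a binary tree and obtained metrics with $R\geq6$ and arbitrarily large width. Sweeney \cite{Sw} refined the tunnel construction and showed that the associated stability statement fails even under bounds on volume and diameter. For this reason the stability conjectures discussed in \cite{Sw} assume a lower bound on
\[
\MinA(M,g)=\inf\{|\Sigma| : \Sigma\subset M\text{ is a closed minimal surface}\}.
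\]
Stability has been proved under rotational symmetry \cite{SS} and under positive sectional curvature \cite{BM}. These examples raise two more basic questions. How large can the width be when only the scalar curvature is bounded below? Is there a notion of width for which the sharp theorem survives? We answer both below.

Throughout, $(M,g)$ is a closed, connected, oriented Riemannian three-manifold with first Betti number $b_1$, and $P(X)$ is the perimeter of $X\subset M$. A \emph{sweepout} is a family $(X_s)_{s\in[0,1]}$ of sets of finite perimeter, continuous in $L^1$, with $X_0=M$ and $X_1=\emptyset$. The Almgren--Pitts width is
\[
W(M,g)=\inf_{(X_s)}\ \sup_s P(X_s).
\]
By min-max theory, $\MinA\leq W$; see \cite{Pi} and \cite[Section 5]{Zh}.

On a surface of genus $\gamma$, the width is at most $C(1+\gamma)^{1/2}\mathrm{area}^{1/2}$ for every metric \cite{BS}. Guth \cite{Gu} proved a width--volume inequality for Euclidean domains. On $\bS^3$, however, no such inequality holds for all metrics \cite{PS}. Glynn-Adey and Liokumovich \cite{GL} proved one under a lower bound on the Ricci curvature, as did Sabourau \cite{Sa} when the Ricci curvature is nonnegative. Our first theorem shows that in dimension three scalar curvature suffices.

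\begin{mainthm}\label{thmA}
Suppose $R\geq-\kappa$ for some $\kappa\geq0$. Then
\[
W(M,g)\leq 14\,(1+b_1)^{1/3}\vol(M)^{2/3}+6\sqrt\kappa\,\vol(M).
\]
Moreover, whatever the topology of $M$,
\[
\MinA(M,g)\leq 14\vol(M)^{2/3}+6\sqrt\kappa\,\vol(M).
\]
\end{mainthm}

In particular, every metric of nonnegative scalar curvature on $\bS^3$ has $W\leq14\vol^{2/3}$. The second inequality shows that the $\MinA$ hypothesis, introduced to exclude bubbling, also excludes volume collapse. To our knowledge, no bound for the width in terms of volume was previously known under a scalar curvature hypothesis alone.

Montezuma's examples have large width because a sweepout must keep many tunnels cut at once. This suggests treating the branches separately. A \emph{branched sweepout} consists of the following.
\begin{enumerate}
\item A finite rooted tree whose vertices are smooth open subsets of $M$. The root is $M$, and the children of a vertex $D$ have pairwise disjoint closures contained in $D$.
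\item For each vertex $D$, an $L^1$-continuous family of subsets of $D$ which starts at $D$ and ends at the union of its children. At a leaf this union is empty.
\end{enumerate}
Its area is the supremum of the perimeters of all these sets. The \emph{branched width} $W_b(M,g)$ is the infimum of these areas. Clearly $W_b\leq W$.

\begin{mainthm}\label{thmB}
Suppose $b_1=0$ and $R\geq6$. Then $W_b(M,g)\leq4\pi$, with equality if and only if $(M,g)$ is isometric to the unit round sphere.
\end{mainthm}

Liokumovich and M\'aximo \cite{LM} constructed tree-like foliations of three-manifolds of positive scalar curvature with a non-sharp area bound. They allow arbitrary topology and also control diameter and genus. Song \cite{So} proved the sharp bound $\MinA\leq4\pi$ for $R\geq6$. See also the recent work of Marques and Neves \cite{MN2} on surfaces of index one. These results use min-max theory, whereas our proof of Theorem \ref{thmB} uses neither min-max theory nor Ricci flow.

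Ordering the branches carefully gives the correct replacement for the Marques--Neves bound on the ordinary width.

\begin{mainthm}\label{thmC}
Suppose $b_1=0$ and $R\geq6$. Then
\[
W(M,g)\leq4\pi\big(2+\log_2(4+\vol(M))\big).
\]
\end{mainthm}

Tunnel constructions show that the logarithm and the power of $b_1$ cannot be improved. The first family below is essentially Montezuma's.

\begin{mainthm}\label{thmD}
There are a constant $c_0>0$ and sequences $M_j$, $M_j'$ with $R\geq 6$ and volumes tending to infinity such that
\begin{enumerate}
\item $M_j$ is diffeomorphic to $\bS^3$ and $W(M_j)\geq c_0\log\vol(M_j)$;
\item $b_1(M_j')\to\infty$ and $W(M_j')\geq c_0\,b_1(M_j')^{1/3}\vol(M_j')^{2/3}$.
\end{enumerate}
\end{mainthm}

\begin{table}[ht]
\centering
\begin{tabular}{|c|c|c|c|}
\hline
&\textsc{Hypotheses}&\textsc{Bound}&\textsc{Optimal feature}\\\hline
Theorem \ref{thmA}&$R\geq0$&$W\lesssim(1+b_1)^{1/3}\vol^{2/3}$&power of $b_1$\\\hline
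Theorem \ref{thmB}&$R\geq6$, $b_1=0$&$W_b\leq4\pi$&constant, with rigidity\\\hline
Theorem \ref{thmC}&$R\geq6$, $b_1=0$&$W\lesssim\log(2+\vol)$&growth rate\\\hline
\end{tabular}
\caption{The upper bounds and the sense in which each is optimal.}
\end{table}

We do not control the genus of our surfaces. Our bounds therefore concern the Almgren--Pitts width, not the possibly larger Simon--Smith width used in \cite{MN,Sw}. The constants in Theorems \ref{thmA} and \ref{thmC} are not sharp.

The main tool is the weak inverse mean curvature flow of Huisken and Ilmanen \cite{HI}. Geroch monotonicity bounds $\int H^2$ along the flow, so the area can only grow if a definite volume is swept out. This observation goes back to Bray and Neves \cite{BN} and Shi \cite{Sh}. The weak flow does not give a sweepout, however. It does not exist on a closed manifold, it jumps over regions of uncontrolled width, and its monotonicity deteriorates when the surface disconnects. We run the flow only inside a thin collar, replace its jumps by a slow descent of the area, and restart it separately in each component of the unswept region. The bound on $\int H^2$ also makes the collars uniformly thin, which forces the process to end.

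Section \ref{bg} contains background. Section \ref{constr} proves the two construction propositions. We deduce Theorem \ref{thmA} in Section \ref{below}, and Theorems \ref{thmB} and \ref{thmC} in Section \ref{six}. The examples are in Section \ref{tunnels}.

\section{Background}\label{bg}

For a closed surface $\Sigma$ we write $Q(\Sigma)=\int_\Sigma H^2$, where $H$ is the sum of the principal curvatures.

\subsection{Sets of finite perimeter}
We refer to \cite{Ma}. Perimeter is lower semicontinuous in $L^1$, sets of bounded perimeter form a compact class, and
\begin{equation}\label{submod}
P(X\cup Y)+P(X\cap Y)\leq P(X)+P(Y).
\end{equation}
A set $X$ is \emph{almost minimizing} if there are $\Lambda,r_0>0$ such that
\[
P(X)\leq P(X')+\Lambda\vol(X\triangle X')
\]
whenever $X\triangle X'$ is compactly contained in a ball of radius $r_0$. In dimension three such a set agrees almost everywhere with an open set whose boundary is a $C^{1,\alpha}$ surface of bounded weak mean curvature \cite[Part III]{Ma}. We always use this representative. By elliptic regularity, the boundary is of class $W^{2,p}$ for all $p<\infty$.

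\subsection{Weak inverse mean curvature flow}
The following statement collects Theorems 1.3, 3.1 and 5.7 and Lemmas 1.4, 1.6, 4.2 and 5.1 of \cite{HI}. The conical ends supply the subsolution required there.

\begin{theorem}[Huisken--Ilmanen]\label{HI}
Let $(U,\tilde g)$ be a complete connected three-manifold which, outside a compact set, is a finite union of ends $dr^2+r^2h$ over closed surfaces. Let $E_0$ be a nonempty, connected, precompact, smooth open set. Then there is a proper locally Lipschitz function $u$ with $E_0=\{u<0\}$ such that, for $t\geq0$, the sets
\[
E_t=\{u<t\},\quad E_t^+=\operatorname{int}\{u\leq t\},\quad N_t=\partial E_t,\quad N_t^+=\partial E_t^+
\]
have the following properties.
\begin{enumerate}
\item $E_t$ is connected and almost minimizing. The surfaces $N_t$, $N_t^+$ are $C^{1,\alpha}$ with bounded weak mean curvature, and $\{u\leq t\}=\overline{E_t^+}$.
\item Among precompact sets containing $E_t$, the set $E_t^+$ has least perimeter. If $t>0$, so does $E_t$.
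\item $|N_0^+|\leq|N_0|$, $Q(N_0^+)\leq Q(N_0)$, and $|N_t|=e^t|N_0^+|$ for $t>0$.
\item For almost every $t>0$, we have $H=|\nabla u|>0$ almost everywhere on $N_t$.
\item For every $t>0$,
\begin{equation}\label{geroch}
e^{t/2}Q(N_t)\leq Q(N_0^+)+\int_0^te^{s/2}\Big(4\pi\chi(N_s)-\int_{N_s}R\Big)ds.
\end{equation}
\end{enumerate}
\end{theorem}

H\"older's inequality gives $\int_{N_s}H^{-1}\geq|N_s|^{3/2}Q(N_s)^{-1/2}$. So if $Q(N_s)\leq Q'$ for $0<s<t$, then (3), (4) and the coarea formula give
\begin{equation}\label{growth}
|N_t|^{3/2}\leq|N_0^+|^{3/2}+\tfrac32\sqrt{Q'}\,\vol(E_t\setminus E_0^+).
\end{equation}

\section{Flowing and Branching}\label{constr}

A \emph{region} is a smooth open set $D\subset M$ such that $D$ and $M\setminus\overline D$ are both nonempty and connected. A \emph{$\delta$-chain} from $X$ to $Y$ is a finite sequence
\[
X=X_0\supset X_1\supset\dots\supset X_m=Y,\qquad\vol(X_i\setminus X_{i+1})\leq2\delta.
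\]
Its \emph{area} is $\max_iP(X_i)$.

Let $k(L)$ be the largest number of components of a closed $C^1$ surface of area at most $L$ which divides $M$ into two connected sets. If one component of such a surface is discarded, the others have connected complement, so they are independent in $H_2(M;\mathbb Q)$. Hence
\begin{equation}\label{kL}
k(L)\leq1+b_1.
\end{equation}

The first proposition describes one step of the construction. It uses no curvature hypothesis.

\begin{prop}[Advancing a Region]\label{step}
Let $D$ be a region and $d=\dist(\cdot,M\setminus D)$. Suppose that $\vol\{0<d<4\rho\}\leq\delta$ and $\max d\geq4\rho$. Then there are an open set $U$ with $M\setminus D\subset U\subset M$, a metric $\tilde g$ on $U$ as in Theorem \ref{HI}, and a time $T\geq0$ such that the flow from $E_0=M\setminus\overline D$ and the surface $S=N_T$ satisfy the following.
\begin{enumerate}
\item $\tilde g=g$ near $\overline{E_T}$. For $0<t<T$, the surface $N_t$ divides $M$ into two connected sets.
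\item There is $v>0$ such that for every $\eps>0$ there are regions $D_1,\dots,D_m$, $m\geq0$, with disjoint closures contained in $M\setminus\overline{E_T}$, for which
\begin{enumerate}
\item $\sum|\partial D_i|\leq|S|+\eps$, $\ \sum Q(\partial D_i)\leq Q(S)+\eps$, and $\vol(D\setminus\bigcup D_i)\geq v$;
\item there is a $\delta$-chain from $D$ to $\bigcup D_i$ of area at most $\max\{|\partial D|,|S|+\eps\}$;
\item for each $i$ there is a point $x\notin D_i$ with $d(x)\geq2\rho$.
\end{enumerate}
\end{enumerate}
\end{prop}

The second proposition iterates the first.

\begin{prop}[Constructing a Tree]\label{tree}
Suppose $R\geq-\kappa$ with $\kappa\geq0$. Let $L>0$, $k\geq k(L)$ and $Q_*>16\pi k+2\kappa L$. Put
\[
c=\tfrac32\sqrt{Q_*},\qquad\Phi(D)=|\partial D|^{3/2}+c\vol(D).
\]
Let $D_0$ be a region with $Q(\partial D_0)<Q_*$ and $\Phi(D_0)<L^{3/2}$. Then for every $\delta>0$ there is a finite tree of regions with root $D_0$ such that, for each vertex $D$,
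\begin{enumerate}
\item the children of $D$ have disjoint closures in $D$, and each child $D'$ satisfies $\Phi(D')\leq\Phi(D)$;
\item there is a $\delta$-chain from $D$ to the union of its children of area at most $\Phi(D)^{2/3}$.
\end{enumerate}
\end{prop}

We first show that chains can be made continuous and that collars are uniformly thin. Then we prove the two propositions.

\subsection{Crossing a set of small volume}
Interpolation results of the following kind are familiar in min-max theory; compare \cite{CL,Zh}.

\begin{lemma}\label{interp}
For every $\eta>0$ there is $\delta>0$ with the following property. If $A\subset B$ have finite perimeter and $\vol(B\setminus A)\leq2\delta$, then $A$ and $B$ are joined by a nested $L^1$-continuous family of sets of perimeter at most $\max\{P(A),P(B)\}+\eta$.
\end{lemma}

\begin{proof}
Choose $r$ so that all geodesic spheres of radius at most $2r$ are smooth and have area at most $\eta/4$. Cover $M$ by balls $B(x_i,r)$, $1\leq i\leq m$, and put $\delta=\eta r/(8m)$.

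Let $Z=B\setminus A$, and let $Y$ minimize perimeter among the sets between $A$ and $B$. By the coarea formula, we can choose $r_i\in(r,2r)$ such that $\partial B(x_i,r_i)$ meets $Z$ in area at most $2\delta/r$. We can also arrange that this sphere is null for the perimeter measures of $A$, $B$ and $Y$. Let $O_s$ be the increasing family from $\emptyset$ to $M$ obtained by growing the balls $B(x_i,r_i)$ one after another. For almost every $s$,
\[
|\partial O_s\cap Z|\leq2m\delta/r+\eta/4=\eta/2.
\]
Put $X_s=(Y\cap O_s)\cup(A\setminus O_s)$ and $X_s'=(A\cap O_s)\cup(Y\setminus O_s)$. Since $A$ and $Y$ agree outside $Z$, for almost every $s$ we have
\[
P(X_s)+P(X_s')\leq P(A)+P(Y)+2|\partial O_s\cap Z|.
\]
But $P(X_s')\geq P(Y)$, so $P(X_s)\leq P(A)+\eta$. By lower semicontinuity this holds for all $s$. The family $X_s$ increases from $A$ to $Y$. In the same way, $(B\cap O_s)\cup(Y\setminus O_s)$ increases from $Y$ to $B$ and has perimeter at most $P(B)+\eta$.
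\end{proof}

\subsection{Collars}

\begin{lemma}\label{collar}
Given $L,Q_*,\delta>0$, there is $\rho>0$ such that the $4\rho$-neighborhood of any smooth closed surface $\Sigma\subset M$ with $|\Sigma|\leq L$ and $Q(\Sigma)\leq Q_*$ has volume at most $\delta$.
\end{lemma}

\begin{proof}
Embed $M$ isometrically in a Euclidean space. The Euclidean mean curvature vector $\vec H$ of $\Sigma$ satisfies $\int|\vec H|^2\leq Q_*+CL$, where $C$ denotes constants depending only on the embedding. For $x\in\Sigma$, Simon's monotonicity inequality \cite[(1.3)]{Si} gives
\[
1\leq C\Big(\rho^{-2}|\Sigma\cap B_\rho(x)|+\int_{\Sigma\cap B_\rho(x)}|\vec H|^2\Big).
\]
Hence a maximal $2\rho$-separated subset of $\Sigma$ has at most $C(L\rho^{-2}+Q_*+L)$ points. The Euclidean balls of radius $6\rho$ about these points cover the neighborhood. Each of them meets $M$ in volume at most $C\rho^3$. The total tends to zero with $\rho$.
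\end{proof}

\subsection{Running the flow}
We begin the proof of Proposition \ref{step}. The set $\{d\leq3\rho\}$ is connected. Choose a connected smooth open set $U$ with
\[
\{d\leq3\rho\}\subset U\subset\{d<4\rho\}.
\]
Then $K=M\setminus U$ is nonempty. Choose a metric $\tilde g\geq g$ on $U$ which equals $g$ on $\{d\leq3\rho\}$ and has the form $dr^2+r^2g|_{\partial U}$ near $\partial U$, where $r=1/\dist(\cdot,\partial U)$. Let $u$ be the flow from $E_0$ in $(U,\tilde g)$. The sets $C_t=\{u\leq t\}$ are compact.

Call $t\geq0$ \emph{good} if $C_t\subset\{d<2\rho\}$ and $K$ lies in a single component of $M\setminus C_t$. The sets $C_t$ increase, exhaust $U$, and satisfy $C_t=\bigcap_{s>t}C_s$. So the good times form a possibly empty interval $[0,T)$ with $T<\infty$. In particular, $T$ is not good. Put $G=E_T$. Then $\overline G\subset\{d\leq2\rho\}$, so $\tilde g=g$ near $\overline G$.

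Let $0<t<T$. A component of $M\setminus\overline{E_t}$ which missed $K$ would be precompact in $U$. Adding it to $E_t$ would reduce the perimeter, contrary to Theorem \ref{HI}(2). So every component meets $K$. Since $t$ is good, there is only one component. As $E_t$ is connected, this proves (1).

\subsection{Descending to a local minimizer}
From now on perimeters refer to $g$, unless they are written $\tilde P$. Put $F_0=G$. Given $F_i$, minimize perimeter among the sets $X\supset F_i$ with $\vol(X\setminus F_i)\leq2\delta$, and let $F_{i+1}$ be a minimizer of greatest volume. Stop at the first $i$ for which $\vol(F_{i+1}\setminus F_i)\leq\delta$, and put $F=F_{i+1}$. This happens after finitely many steps. The perimeters $P(F_i)$ are nonincreasing, and by construction
\begin{equation}\label{outer}
P(X)>P(F)\quad\text{if }X\supset F\text{ and }0<\vol(X\setminus F)\leq\delta.
\end{equation}
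We also have
\begin{equation}\label{inner}
P(X)\geq P(F)\quad\text{if }G\subset X\subset F.
\end{equation}
Indeed, suppose \eqref{inner} holds with $F_j$ in place of $F$, and let $G\subset X\subset F_{j+1}$. Then \eqref{submod} gives
\[
P(X)\geq P(X\cup F_j)+P(X\cap F_j)-P(F_j)\geq P(F_{j+1}),
\]
so \eqref{inner} follows by induction. Combining \eqref{submod}, \eqref{outer} and \eqref{inner}, we obtain
\begin{equation}\label{local}
P(X)\geq P(F)\quad\text{if }X\supset G\text{ and }\vol(X\setminus F)\leq\delta.
\end{equation}

\begin{lemma}\label{regular}
The set $F$ is almost minimizing and connected. Moreover, $|\partial F|\leq|S|$ and $Q(\partial F)\leq Q(S)$.
\end{lemma}

\begin{proof}
The set $G$ is almost minimizing, say with constant $\Lambda$. If $X\triangle F$ lies in a small ball, then by \eqref{local} and \eqref{submod},
\[
P(F)\leq P(X\cup G)\leq P(X)+P(G)-P(X\cap G)\leq P(X)+\Lambda\vol(X\triangle F).
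\]
So $F$ is almost minimizing. Since $G$ is connected, \eqref{inner} shows that $F$ has no component other than the one containing $G$.

We already know that $|\partial F|\leq P(G)=|S|$. By \eqref{local}, the surface $\partial F\setminus S$ is minimal. Near a point of $\partial F\cap S$ both surfaces are $W^{2,p}$ graphs over a common plane. Their first and second derivatives agree almost everywhere on the set where the graphs coincide, and hence so do their mean curvatures. Thus $Q(\partial F)\leq Q(S)$.
\end{proof}

\begin{lemma}\label{progress}
Each component of $M\setminus\overline F$ omits a point $x$ with $d(x)\geq2\rho$. Moreover, $\vol(F\setminus E_0)>0$.
\end{lemma}

\begin{proof}
Both claims are clear if $\overline F$ contains a point with $d\geq2\rho$. So suppose $\overline F\subset\{d<2\rho\}$, and write $C=C_T$. The set $F\cap C$ contains $G$ and lies where $\tilde g=g$. By Theorem \ref{HI}(2) and $\tilde g\geq g$,
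\[
P(F\cap C)=\tilde P(F\cap C)\geq\tilde P(C)\geq P(C).
\]
Hence $P(F\cup C)\leq P(F)$ by \eqref{submod}. Also $\vol(C\setminus F)\leq\vol\{0<d<4\rho\}\leq\delta$. So \eqref{outer} forces $\vol(C\setminus F)=0$. Since $C$ is the closure of its interior, $C\subset\overline F\subset\{d<2\rho\}$.

Because $T$ is not good, $C$ must separate two points of $K$. Each component of $M\setminus\overline F$ omits one of them, and $d>3\rho$ on $K$. Finally, $\overline{E_0}$ does not separate $K$, because $D$ is connected. So $F\neq E_0$.
\end{proof}

\subsection{Smoothing the branches}
Let $D_1',\dots,D_m'$ be the components of $M\setminus\overline F$. Since $F$ is connected, each $M\setminus\overline{D_i'}$ is connected. Write $\partial D_i'$ as a $W^{2,p}$ graph, $p>2$, over a nearby smooth surface. Mollify the graph and shift it slightly into $D_i'$. This gives regions $D_i$ with $\overline{D_i}\subset D_i'$ whose boundaries are as close as we like to $\partial D_i'$ in $W^{2,p}$ and in $C^1$.

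Lemmas \ref{regular} and \ref{progress} now give (2a), with $v=\vol(F\setminus E_0)$, and (2c). For a close enough approximation, the sequence
\[
D,\quad M\setminus F_0,\quad M\setminus F_1,\quad\dots,\quad M\setminus F,\quad\textstyle\bigcup D_i
\]
is the chain required in (2b). This proves Proposition \ref{step}. \qed

\subsection{Constructing the tree}
We now prove Proposition \ref{tree}. Take $\rho$ from Lemma \ref{collar}. We construct the tree recursively, keeping
\begin{equation}\label{inv}
Q(\partial D)<Q_*,\qquad\Phi(D)<L^{3/2}
\end{equation}
at every vertex. These inequalities imply $\vol\{0<d<4\rho\}\leq\delta$, where $d=\dist(\cdot,M\setminus D)$.

If $\max d<4\rho$, then $\vol(D)\leq\delta$. We make $D$ a leaf and use the chain $D\supset\emptyset$.

Otherwise, apply Proposition \ref{step}. Put
\[
Q'=\max\{Q(\partial D),\,16\pi k+2\kappa L\}<Q_*,\qquad c'=\tfrac32\sqrt{Q'}<c.
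\]
Suppose $0<t\leq T$ and $|N_s|\leq L$ for $0<s<t$. Then $\chi(N_s)\leq2k$ for these $s$. So \eqref{geroch} gives, for $0<s\leq t$,
\[
e^{s/2}Q(N_s)\leq Q(\partial D)+(e^{s/2}-1)(16\pi k+2\kappa L)\leq e^{s/2}Q'.
\]
By \eqref{growth},
\[
|N_t|^{3/2}\leq|\partial D|^{3/2}+c'\vol(E_t\setminus E_0)\leq\Phi(D)<L^{3/2}.
\]
Since $|N_t|=e^t|N_0^+|$ is continuous in $t$ and $|N_0^+|<L$, these estimates hold up to $t=T$. Thus
\[
Q(S)\leq Q',\qquad|S|^{3/2}\leq|\partial D|^{3/2}+c'\vol(E_T\setminus E_0).
\]
These two inequalities are trivial if $T=0$.

Choose $\eps$ so small that $Q'+\eps<Q_*$ and $(|S|+\eps)^{3/2}\leq|S|^{3/2}+(c-c')v$. Let the regions $D_i$ be the children of $D$. By (2a),
\[
(|S|+\eps)^{3/2}+c\vol\big(\textstyle\bigcup D_i\big)\leq\Phi(D).
\]
This gives (1) and (2) at $D$, and \eqref{inv} at each child.

It remains to see that the tree is finite. Every vertex has finitely many children. Along a path $D^0\supset D^1\supset\cdots$ in the tree, (2c) provides points $x_j\notin D^{j+1}$ with $\dist(x_j,M\setminus D^j)\geq2\rho$. These points are $2\rho$-separated. Since $M$ is compact, the lengths of such paths are uniformly bounded. \qed

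\section{Manifolds with scalar curvature bounded below}\label{below}

To turn a tree into a single chain, we always sweep the child of largest volume last.

\begin{lemma}\label{order}
Consider a tree as in Proposition \ref{tree} whose chains all have area at most $a\in(0,\infty]$. Put
\[
\sigma(w)=\sum_{j=0}^\infty\min\big\{a,\,(c\,2^{-j}w)^{2/3}\big\}.
\]
Then from each vertex $D$ there is a $\delta$-chain to $\emptyset$ of area at most $|\partial D|+\sigma(\vol D)$.
\end{lemma}

\begin{proof}
We use induction, starting from the leaves. Let $w=\vol(D)$. The chains at $D$ and at all of its descendants have area at most
\[
\beta=\min\{a,\Phi(D)^{2/3}\}\leq|\partial D|+\min\{a,(cw)^{2/3}\}.
\]
Follow the chain from $D$ to the union of its children. Set aside one child of largest volume, and remove the others one at a time using the inductive hypothesis. Each of these others has volume at most $w/2$. While one of them is being removed, its remaining siblings are fixed. So the total perimeter is at most $\beta+\sigma(w/2)$.

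Only the largest child now remains. Repeat the procedure with it, then with its largest child, and so on. The bound $\beta+\sigma(w/2)$ holds at every stage, and it is at most $|\partial D|+\sigma(w)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
Write $V=\vol(M)$. Let $k\geq1$ and
\[
L>(36\pi k)^{1/3}V^{2/3}+(9\kappa/2)^{1/2}V.
\]
We claim that
\begin{equation}\label{claim}
k(L)\leq k\quad\Longrightarrow\quad W(M,g)\leq2.71\,L.
\end{equation}
The choice of $L$ gives $L^3>\frac94(16\pi k+2\kappa L)V^2$. So we can choose $Q_*>16\pi k+2\kappa L$ with $cV<L^{3/2}$. Let $D_0$ be the complement of a small closed geodesic ball. As its radius tends to zero, $Q(\partial D_0)\to16\pi$ and $|\partial D_0|\to0$. Hence Proposition \ref{tree} applies when the radius is small.

Given $\eta>0$, take $\delta$ from Lemma \ref{interp}. Lemma \ref{order} with $a=\infty$ gives a $\delta$-chain from $D_0$ to $\emptyset$ of area at most
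\[
|\partial D_0|+\frac{(cV)^{2/3}}{1-2^{-2/3}}\leq|\partial D_0|+2.71\,L.
\]
Sweep the ball by concentric spheres, and fill in each step of the chain by Lemma \ref{interp}. This gives $W\leq|\partial D_0|+2.71L+\eta$. Letting $\eta$ and the radius tend to zero proves \eqref{claim}.

Note that $2.71(36\pi)^{1/3}<14$ and $2.71(9/2)^{1/2}<6$. By \eqref{kL}, the first inequality of the theorem follows from \eqref{claim} with $k=1+b_1$.

For the second inequality, take $k=1$. If $k(L)\leq1$, then $\MinA\leq W\leq2.71L$. Otherwise some disconnected surface of area at most $L$ divides $M$ into two connected sets. Each of its components is nonseparating, and so is nonzero in $H_2(M;\mathbb Z)$. Minimizing area in this class gives a smooth closed minimal surface of area at most $L$.
\end{proof}

\section{Manifolds with scalar curvature at least six}\label{six}

In this section $b_1=0$ and $R\geq6$. We first find a suitable starting surface. Expansions of the following kind are well known; compare \cite{MT}.

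\begin{lemma}\label{start}
If $\Ric\not\equiv2g$, there are arbitrarily small perturbed geodesic spheres $\Sigma$ with $Q(\Sigma)+4|\Sigma|<16\pi$.
\end{lemma}

\begin{proof}
Write $\mu(\Sigma)=16\pi-Q(\Sigma)-4|\Sigma|$. Let $S_r$ be the geodesic sphere of radius $r$ about $p$, with unit normal $\nu$. Its mean curvature is $H=\frac2r-\frac r3\Ric(\nu,\nu)+O(r^2)$, and
\[
\mu(S_r)=\tfrac{8\pi}3(R(p)-6)r^2+O(r^3).
\]
So we may assume $R\equiv6$. Then $E=\Ric-2g$ is trace free and divergence free. Choose $p$ with $E_p\neq0$. The Gauss equation and the Gauss--Bonnet theorem give
\[
\mu(S_r)=-\int_{S_r}\big(4E(\nu,\nu)+2|\mathring A|^2\big),
\]
where $\mathring A$ is the trace-free second fundamental form.

In normal coordinates, $\nabla^2(|x|^2/2)=g-\frac13\mathrm{Rm}(\cdot,x,x,\cdot)+O(|x|^3)$. The divergence theorem therefore yields
\[
r\int_{S_r}E(\nu,\nu)=\int_{B_r}\big\langle E,\nabla^2(|x|^2/2)\big\rangle=-\frac{4\pi}{45}|E_p|^2r^5+O(r^6).
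\]
Also, $\mathring A$ equals $-r/3$ times the trace-free tangential part of $E$, up to $O(r^2)$. The squared norm of that part has average $\frac25|E_p|^2$ over the unit sphere. Thus $\int_{S_r}|\mathring A|^2=\frac{8\pi}{45}|E_p|^2r^4+O(r^5)$. The two contributions cancel, and $\mu(S_r)=O(r^5)$.

The first variation of $\mu$ with normal speed $\psi$ is
\[
2\int_{S_r}\psi\big(\Delta H+H|\mathring A|^2+HE(\nu,\nu)\big).
\]
The function $f(\theta)=E_p(\theta,\theta)$ is a spherical harmonic of degree two. So the expression in parentheses equals $4f/r+O(1)$. Let $\Sigma$ be the normal graph of $sr^3f$ over $S_r$. After rescaling by $1/r$, this graph has $C^2$ size $O(sr^2)$. Hence
\[
\mu(\Sigma)=r^4\Big(8s\int_{\bS^2}f^2+O(s^2)+O(r)\Big).
\]
This is positive if we first fix $s>0$ small and then take $r$ small.
\end{proof}

Fix such a sphere. We take it so small that $|\Sigma|\leq1$ and that the ball it bounds is swept out, by dilations in normal coordinates, with area at most $2$. Let $D_0$ be the exterior of this ball.

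\begin{prop}\label{gap}
If $\Ric\not\equiv2g$, there is $a_1\in(2,4\pi)$ such that, for every $\delta>0$, the tree in Proposition \ref{tree} can be constructed with $c=11$ and with all chains of area at most $a_1$.
\end{prop}

\begin{proof}
Take $\kappa=0$, $k=1$, $Q_*=(22/3)^2>16\pi$ and $L$ large. Then $c=11$. The complement of $D_0$ has positive volume. So by the isoperimetric inequality there is $a_0\in(0,|\Sigma|]$ such that
\begin{equation}\label{small}
X\subset\overline{D_0},\quad P(X)\leq a_0\quad\Longrightarrow\quad a_0^{3/2}+11\vol(X)<1.
\end{equation}
For $0<m_0\leq8a_0^{3/2}$, the function
\[
\varphi(A)=16\pi-4A-m_0A^{-1/2}
\]
is nonincreasing on $[a_0,\infty)$. By Lemma \ref{start}, we can fix $m_0$ so that $Q(\Sigma)<\varphi(|\Sigma|)$. Note that $\varphi(A)>0$ implies
\[
A<a_1:=4\pi-\frac{m_0}{8\sqrt\pi}.
\]

Call a vertex \emph{small} if $\Phi(D)<1$. All descendants of a small vertex are small, and their chains have area less than $1$. We show that, by decreasing $\eps$ at each step of the construction, we can arrange that every vertex is small or satisfies
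\begin{equation}\label{mass}
|\partial D|\geq a_0,\qquad Q(\partial D)<\varphi(|\partial D|).
\end{equation}
The root satisfies \eqref{mass}. Let $D$ be a vertex satisfying \eqref{mass}. Then $|\partial D|<a_1$, so there is nothing to prove unless Proposition \ref{step} is applied to $D$.

Suppose first that $T>0$ and $|N_0^+|\leq a_0$. By \eqref{growth} and \eqref{small},
\[
|S|^{3/2}+11\vol(M\setminus E_T)\leq|N_0^+|^{3/2}+11\vol(M\setminus E_0^+)<1.
\]
For small $\eps$, all the children are then small, and the chain at $D$ has area at most $a_1$.

In the remaining cases we claim that $|S|\geq a_0$ and $Q(S)<\varphi(|S|)$. If $T=0$, this is \eqref{mass}. Otherwise $a_0<|N_0^+|\leq|\partial D|$, so
\[
Q(N_0^+)\leq Q(\partial D)<\varphi(|\partial D|)\leq\varphi(|N_0^+|).
\]
For $0<t<T$ the surface $N_t$ is connected, by \eqref{kL}. Inserting $\chi\leq2$, $R\geq6$ and $|N_t|=e^t|N_0^+|$ in \eqref{geroch}, we find
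\[
|S|^{1/2}\big(16\pi-Q(S)-4|S|\big)\geq|N_0^+|^{1/2}\big(16\pi-Q(N_0^+)-4|N_0^+|\big)>m_0.
\]
This proves the claim.

Now choose $\eps$ so that $Q(S)+\eps<\varphi(|S|+\eps)$. Then $|S|+\eps<a_1$, so the chain at $D$ has area at most $a_1$. A child with $|\partial D_i|\geq a_0$ satisfies \eqref{mass}, since $\varphi$ is nonincreasing. Any other child is small, by \eqref{small}.
\end{proof}

\begin{lemma}\label{forms}
If $M=\bS^3/\Gamma$ has constant curvature one and $\Gamma\neq1$, then $W<4\pi$. On the unit sphere, $W_b=W=4\pi$.
\end{lemma}

\begin{proof}
If $\Gamma=\{\pm1\}$, the tori $\{|z_1|=\cos s\}\subset\bS^3\subset\mathbb C^2$ descend to a sweepout of area $\pi^2$. Otherwise some $\gamma\in\Gamma\setminus\{1\}$ moves a given point $p$ by less than $\pi$. The ball of radius $r$ about the image of $p$ has perimeter at most the area of
\[
\{x\in\bS^3:\dist(x,p)=r\leq\dist(x,\gamma p)\}.
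\]
This area is continuous in $r\in[0,\pi]$ and is always less than $4\pi$. So $W<4\pi$.

On the unit sphere, $W_b\leq W\leq4\pi$. The isoperimetric profile is concave, so a set of volume $w\leq\pi^2$ has perimeter at least $4w/\pi$. In any branched sweepout there is a vertex $D$ with $\vol(D)>\pi^2$ whose children each have volume at most $\pi^2$. If their union has volume at most $\pi^2$, then the family at $D$ contains a set of volume exactly $\pi^2$. Otherwise the perimeters of the children add up to more than $4\pi$. In both cases the area is at least $4\pi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
If $\Ric\equiv2g$, then $M$ has constant curvature one and Lemma \ref{forms} applies. Otherwise, given $\eta>0$, take $\delta$ from Lemma \ref{interp} and the tree from Proposition \ref{gap}. Add $M$ as a new root with the single child $D_0$, and fill in all the chains. The result is a branched sweepout of area at most $a_1+\eta$. Since $a_1$ does not depend on $\delta$, we get $W_b\leq a_1<4\pi$.
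\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
By Lemma \ref{forms} we may assume $\Ric\not\equiv2g$. Apply Lemma \ref{order} with $a=4\pi$ and $c=11$ to the tree of Proposition \ref{gap}. Let $V=\vol(M)$ and $\ell=\max\{0,\log_2(V/4)\}$. At most $\ell+1$ indices $j$ satisfy $2^{-j}V>4$. Since $44^{2/3}<4\pi$, the remaining terms of $\sigma(V)$ add up to at most $2.71\cdot4\pi$. By Lemma \ref{interp},
\[
W\leq1+4\pi(\ell+3.71)\leq4\pi(\ell+4)\leq4\pi\big(2+\log_2(4+V)\big).\qedhere
\]
\end{proof}

\section{Manifolds with many tunnels}\label{tunnels}

The Gromov--Lawson tunnel construction \cite{GrL,Sw} gives, after scaling, compact manifolds $B_1,B_2,B_3$ with $R\geq6$, where $B_i$ is diffeomorphic to $\bS^3$ minus $i$ balls. All their boundary components have product collars over one fixed round sphere. By lengthening collars, we may assume the three blocks have the same volume $v_0$.

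Let $\Gamma$ be a finite connected simple graph whose degrees lie in $\{1,2,3\}$. Place a copy of $B_i$ at each vertex of degree $i$, and glue the blocks along the edges using fixed isometries. The resulting manifold $M_\Gamma$ has $R\geq6$, volume $v_0|\Gamma|$, and $b_1(M_\Gamma)=b_1(\Gamma)$. It is a sphere if $\Gamma$ is a tree. For a set $I$ of vertices, let $\partial I$ be the set of edges joining $I$ to its complement.

\begin{lemma}\label{graph}
There is a constant $C$ independent of $\Gamma$ such that, for every integer $0\leq j\leq|\Gamma|$,
\[
\min_{|I|=j}|\partial I|\leq C\,W(M_\Gamma).
\]
\end{lemma}

\begin{proof}
Every sweepout contains a set $X$ of volume $jv_0$. Let $I_0$ be the set of blocks more than half of whose volume lies in $X$. The relative isoperimetric inequality on single blocks gives $\big||I_0|-j\big|\leq CP(X)$. The same inequality on unions of two adjacent blocks gives $|\partial I_0|\leq CP(X)$. Now add or remove vertices until exactly $j$ remain. Each change adds at most three boundary edges.
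\end{proof}

\begin{proof}[Proof of Theorem \ref{thmD}]
For (1), we use a counting argument as in \cite{Mo}. Let $\Gamma$ be the complete binary tree with $2^h-1$ vertices. Choose $j<2^h$ whose binary expansion consists of $\lfloor h/2\rfloor$ isolated ones.

Suppose $|I|=j$ and $|\partial I|=q$. The indicator function of $I$ is a signed sum of the indicator functions of at most $q+1$ complete subtrees. Each of these has $2^i-1$ vertices for some $i$. So $j$ is a signed sum of at most $2q+2$ powers of two. Adding or subtracting a power of two increases the number of runs of ones in a binary expansion by at most one. Hence $2q+2\geq\lfloor h/2\rfloor$. By Lemma \ref{graph}, $W(M_\Gamma)\geq c_0\log\vol(M_\Gamma)$ for large $h$.

For (2), let $\Gamma$ run through a family of cubic expander graphs with $N\to\infty$ vertices. Lemma \ref{graph} with $j=N/2$ bounds $W(M_\Gamma)$ below by a fixed multiple of $N$. Since $b_1(M_\Gamma)=N/2+1$ and $\vol(M_\Gamma)=v_0N$, the claim follows.
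\end{proof}

\end{document}
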